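\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\D}{\mathrm D}
\newcommand{\step}[1]{\par\smallskip\noindent$\bullet$ \textsc{#1.}}

\begin{document}

\title{\textbf{\Large Free boundaries of porous medium flow in negative curvature. Eventual smoothness and convexity, and their failure}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In Euclidean space, the free boundary of a compactly supported solution of the porous medium equation becomes smooth after a finite time. We study this property on Cartan--Hadamard manifolds whose curvature is comparable to $-r^{2\mu}$, $\mu>-1$. If large geodesic spheres have almost constant mean curvature, we prove that the support of every solution eventually becomes a smooth, strictly convex ball, with pressure $C^\infty$ up to the boundary. This covers hyperbolic space, the noncompact symmetric spaces of rank one, all model manifolds of the class, and sufficiently pinched manifolds without symmetry.

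Curvature bounds alone are not enough. For every $n\ge3$ and $m>1$ we construct a manifold of pinched negative curvature on which the positivity set of every solution is non-contractible at all large times, and singularities never stop forming.
\end{abstract}

\section{Introduction and outline of results}

We study the porous medium equation (PME)
\begin{equation}\label{pme}
u_t=\Delta u^m\ \text{ in } M\times\R^+,\qquad u(\cdot,0)=u_0,
\end{equation}
with $m>1$, on a Cartan--Hadamard manifold $(M,g)$ of dimension $n\ge2$. The datum $u_0\not\equiv0$ is nonnegative, bounded and compactly supported. We write $\alpha=1/(m-1)$. The pressure $p=m\alpha u^{m-1}$ solves
\begin{equation}\label{press}
p_t=(m-1)p\Delta p+|\nabla p|^2 .
\end{equation}
The positivity set is $\Omega(t)=\{p(\cdot,t)>0\}$, and the free boundary is $\Gamma(t)=\partial\Omega(t)$. A free boundary point is \emph{regular} if, in a space-time neighbourhood of it, $p$ is the positive part of a $C^\infty$ function with nonzero spatial gradient. Otherwise it is \emph{singular}.

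Singular points occur, for instance when a hole in the support closes \cite{AG}. A central theorem of the Euclidean theory says that they stop occurring after a finite time. For nondegenerate data, eventual Lipschitz regularity is due to Caffarelli, V\'azquez and Wolanski \cite{CVW}, $C^{1,\beta}$ regularity to Caffarelli and Wolanski \cite{CW}, smoothness to Koch \cite{Ko}, and eventual concavity of the pressure to Lee and V\'azquez \cite{LV}. Kienzler, Koch and V\'azquez \cite{KKV} removed the nondegeneracy assumption by showing that flat free boundaries are smooth. See \cite{KZ} for equations with drift and \cite{LWZ} for recent progress in the local Euclidean theory.

In negative curvature, the known results concern the position of the free boundary. Let $r$ be the distance from a pole $o$.

$\bullet$ On $\HH^n$, V\'azquez \cite{V} constructed the fundamental solution and an explicit travelling wave, and showed that the support has radius $\sim\alpha\log t/(n-1)$.

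$\bullet$ When the curvature is comparable to $-r^{2\mu}$ with $-1<\mu\le1$, Grillo, Muratori and V\'azquez \cite{GMV} proved a global Harnack principle. It places $\Gamma(t)$ between two spheres with radii of order $(\log t)^{1/(1+\mu)}$. They treated $\mu>1$ in \cite{GMV2}.

\smallskip
As far as we know, eventual regularity has been open for nonradial solutions even on $\HH^n$. The Euclidean proofs use reflections or dilations, which a general manifold does not have. The barriers of \cite{GMV} leave a gap comparable to the radius of the support, whereas flatness requires an error much smaller than the curvature scale $r^{-\mu}$.

\subsection{Description of the results}

We assume that, for some $\mu>-1$ and $0<Q_1\le Q_2$,
\begin{equation}\label{curv}
\mathrm K_\omega\le-Q_1r^{2\mu},\qquad \mathrm{Sect}\ge-Q_2r^{2\mu}\qquad\text{outside a compact set.}
\end{equation}
Here $\mathrm K_\omega$ is the curvature of any plane containing the radial direction, and $\mathrm{Sect}$ is that of any plane.

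\medskip\noindent{\bf Eventual smoothness and convexity.} The mean curvature $\Delta r$ of the sphere $\partial B_\rho(o)$ is of order $\rho^\mu$. Suppose that it is almost constant along each large sphere:
\begin{equation}\label{cmc}
\limsup_{\rho\to\infty}\ \rho^{-\mu}\operatorname*{osc}_{\partial B_\rho(o)}\Delta r\le\delta .
\end{equation}
For small $\delta$, we prove that every solution eventually has a smooth, strictly convex free boundary. The datum needs no symmetry, smoothness or nondegeneracy, and no bounds on derivatives of the curvature are assumed.

\medskip\noindent{\bf Failure under curvature bounds alone.} Without \eqref{cmc} the theorem is false in every dimension $n\ge3$, already for $\mu=0$. In our example the global Harnack principle of \cite{GMV} holds, yet the support always has a tunnel through it.

\medskip\noindent{\bf Method.} We rescale around a distant free boundary point. The limit solves the equation on a limit space, and the Green potential of $u_0$ becomes a positive harmonic function there. We show that this function determines the limit solution, which is therefore one-dimensional. This gives flatness, and a Riemannian version of \cite{KKV} gives smoothness.

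Several tools are borrowed. The pointwise bound by the Green potential is in the manner of Bonforte and V\'azquez \cite{BV}. The barrier at infinity comes from Anderson and Schoen \cite{AS}, and the boundary Harnack iteration is close to that of De Silva and Savin \cite{DS}. The one-dimensional estimates follow Aronson \cite{Ar} and Caffarelli and Friedman \cite{CF}. The hodograph argument follows \cite{DH,Ko}. Changing a warping function inside a tube is a device of Gromov and Thurston \cite{GT}.

\medskip\noindent{\bf Organization of the paper.} Section \ref{prel} collects preliminaries and Section \ref{stat} states the theorems. Section \ref{flat} proves the local regularity theorem, Section \ref{far} proves eventual smoothness, and Section \ref{cex} gives the counterexample. Section \ref{comm} contains comments and open problems.

\section{Preliminaries}\label{prel}

\subsection{Solutions and Green potentials}

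Solutions are nonnegative continuous weak solutions. We use the following standard facts \cite{Vaz07,DGV}. The comparison principle holds. The Dirichlet problem in a cylinder over a ball is well posed for continuous data, so solutions are locally uniform limits of positive smooth solutions. Bounded solutions are locally H\"older continuous, with bounds depending on the metric only through its ellipticity and $C^1$ norm.

The solution of \eqref{pme} is bounded and has constant mass. It has compact support at each time, because Euclidean Barenblatt profiles are supersolutions. By the B\'enilan--Crandall estimate \cite{BC},
\begin{equation}\label{BC}
t\mapsto t^\alpha u(x,t)\quad\text{is nondecreasing.}
\end{equation}
In particular $\Omega(t)$ increases. Replacing $u_0$ by $u(\cdot,1)$, we assume that $u_0$ is continuous.

\begin{lem}\label{wait}
Let $d$ be the Riemannian or coordinate distance from $y$, and suppose that $|\nabla d|^2\le C_0$ and $\Delta d^2\le C_0$ on $B=\{d\le\rho\}$. Let $p\le\Pi$ on $B\times[t_1,t_2]$ and $p(\cdot,t_1)=0$ on $B$. If $\Pi(t_2-t_1)\le c\rho^2$, with $c=c(m,C_0)$, then $p(y,t_2)=0$.
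\end{lem}
\begin{proof}
Compare with the supersolution $A(t)d^2$, where $A'=(m+3)C_0A^2$ and $A(t_1)=\Pi/\rho^2$.
\end{proof}

By this lemma and \eqref{BC}, the space-time boundary of $\{p>0\}$ in $t>0$ is the union of the sets $\Gamma(t)\times\{t\}$.

All our manifolds have a minimal Green function $G(x,\cdot)$ that tends to zero at infinity. Let $\cG$ be the Green operator, and set
\[
\Phi=\cG u_0,\qquad w(x,t)=\int_0^tu^m(x,t')\,dt' .
\]
By \eqref{BC}, $\Omega(t)=\{w(\cdot,t)>0\}$.

\begin{lem}\label{pot}
{\rm(i)} We have $w=\Phi-\cG u(t)$ and $u^m\le\alpha\Phi/t$.

{\rm(ii)} $\cG u(t)$ decreases to $0$ locally uniformly, and the sets $\Omega(t)$ exhaust $M$.

{\rm(iii)} Let $B_\rho(x)$ be disjoint from $\operatorname{supp}u_0$, with $\mathrm{Sect}\ge-C_0\rho^{-2}$ on it. There is $c=c(n,m,C_0)>0$ such that $u(\cdot,t)=0$ on $B_{\rho/2}(x)$ whenever $t\,(\sup_{B_\rho(x)}\Phi)^{m-1}\le c\rho^{2m}$.
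\end{lem}
\begin{proof}
The function $w(\cdot,t)$ has compact support and $\Delta w=u-u_0$. This gives the identity in (i). Hence $\Phi\ge\int_t^\infty u^m\ge tu^m(\cdot,t)/\alpha$ by \eqref{BC}. So $u(t)\to0$ uniformly. Since the mass is constant and $G(x,\cdot)$ vanishes at infinity, (ii) follows.

For (iii), put $A=\sup_{B_\rho(x)}\Phi$. By Lemma \ref{wait}, $u$ vanishes on $B_{3\rho/4}(x)$ for small times. During $[2^{-i-1}t,2^{-i}t]$ we have $p\le C(2^iA/t)^{1-1/m}$ on $B_\rho(x)$. By Lemma \ref{wait}, the ball on which $u$ vanishes loses at most $C(2^{-i}tA^{m-1})^{1/(2m)}$ of its radius in this interval. Sum over $i\ge0$.
\end{proof}

\subsection{Geometric preliminaries}\label{geo}

Assume \eqref{curv}, and put $\kappa=r^\mu$ and $s=r^{1+\mu}/(1+\mu)$. We use Hessian comparison with the models of \cite[Lemmas 4.1 and 4.2]{GMV}, whose proofs work for all $\mu>-1$. As $r\to\infty$, the eigenvalues of $\nabla^2r$ on $\nabla r^\perp$ lie between $(\sqrt{Q_1}-o(1))\kappa$ and $(\sqrt{Q_2}+o(1))\kappa$. Hence, for large $r$,
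\begin{equation}\label{slow}
|\nabla s|=\kappa,\quad\Delta s\ge c\kappa^2,\quad|\nabla\log\kappa|=o(\kappa),\quad\Delta\log\kappa=o(\kappa^2).
\end{equation}
So $e^{-c's}$ is superharmonic near infinity for small $c'>0$. This shows that $G$ exists and vanishes at infinity.

A \emph{diverging sequence} consists of manifolds $M_j$, solutions $u_j$ and points $x_j\in M_j$ with the following properties. The $M_j$ satisfy \eqref{curv} with the same $n,Q_1,Q_2$, and \eqref{cmc} with $\delta_j\to0$. The point $x_j$ is so far out that, on the ball of radius $j/\kappa(x_j)$ around it, $|\kappa/\kappa(x_j)-1|\le1/j$, every estimate stated for large $r$ holds, and every $o(1)$ is at most $1/j$. We will always be free to take $x_j$ as far out as we wish.

The metrics $g_j=\kappa(x_j)^2g$ have uniformly bounded curvature on larger and larger balls around $x_j$, and infinite injectivity radius. So a subsequence converges to a complete connected pointed manifold $(N,g,x_\infty)$. The convergence is in $C^{1,\beta}$, for all $\beta<1$, in harmonic charts of a fixed size \cite[Chapter 11]{Pe}.

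The functions $b_j=\kappa(x_j)(r-r(x_j))$ converge in $C^1_{\rm loc}$ to a function $b$ with $b(x_\infty)=0$. By the Riccati equation, $\Delta_{g_j}b_j$ is uniformly Lipschitz along rays. By \eqref{cmc}, its oscillation on level sets tends to zero. Therefore
\begin{equation}\label{lim}
|\nabla b|=1,\qquad\Delta b=a(b),\qquad\sqrt{Q_1}\le\nabla^2b\le\sqrt{Q_2}\ \text{ on }\nabla b^\perp .
\end{equation}
Here $a$ is Lipschitz and $\Lambda^{-1}\le a\le\Lambda$, with $\Lambda=\Lambda(n,Q_1,Q_2)$. By Schauder theory $b\in C^{2,\beta}$. The flow of $\nabla b$ identifies $N$ with $\R\times\{b=0\}$, so the level sets of $b$ are connected. The function
\[
k(b)=\int_b^\infty\exp\Big(-\int_0^{b'}a\Big)\,db'
\]
is positive and harmonic on $N$, and $\Lambda^{-1}\le-k'/k\le\Lambda$.

\subsection{Two known regularity theorems}

In coordinates, let $\cQ_\rho(x,t)=\overline B_\rho(x)\times[t-\rho,t]$ and $\cQ_\rho=\cQ_\rho(0,0)$. The symbol $\D$ denotes the space-time gradient. We say that $p$ is \emph{$\iota$-close} to an affine function $\ell$ on a set if
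\[
(\ell-\iota)_+\le p\le(\ell+\iota)_+\quad\text{on that set.}
\]

\noindent{\bf Theorem A} \cite[Theorem 1]{KKV}. \emph{There is $\epsilon_*(n,m)>0$ with the following property. If a Euclidean pressure $p$ is $\epsilon$-close to $x_n+t$ in $\cQ_1$, with $\epsilon\le\epsilon_*$, then $p$ is smooth up to the free boundary in $\cQ_{1/2}$, and}
\[
|\D(p-x_n-t)|+|\D^2p|\le C\epsilon\quad\text{in }\cQ_{1/2}\cap\{p>0\}.
\]
(The bound for $p_{tt}$ follows from the other derivative bounds of \cite{KKV} and \eqref{press}.)

\medskip
On $\{(x',z,t):z\ge0\}$, let $C^\beta_s$ be the H\"older space of the cycloidal distance of \cite{DH,Ko}. On bounded sets, $C^\beta\subset C_s^\beta\subset C^{\beta/2}$. Let $C_s^{2+\beta}$ consist of the functions $f$ with $f,f_t,\nabla f,z\nabla^2f\in C_s^\beta$.

\medskip
\noindent{\bf Theorem B} (\cite[Theorem 1.1 and Section 3]{FP}, after \cite{DH,Ko}). \emph{Let $\mathcal Lf=f_t-z\,a^{ik}f_{ik}-b^if_i$. Suppose that the coefficients are in $C_s^\beta$, that $(a^{ik})\ge c\,I$, and that $b^n\ge c$ on $\{z=0\}$, with $c>0$. For $f\in C_s^{2+\beta}$ on a half-ball centred on $\{z=0\}$, the $C_s^{2+\beta}$ norm of $f$ on a smaller concentric half-ball is at most $C(\|\mathcal Lf\|_{C_s^\beta}+\|f\|_{C_s^\beta})$.}

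\section{Statement of the results}\label{stat}

\begin{thm}[Eventual smoothness and convexity]\label{main}
Let $n\ge2$, $m>1$, $0<Q_1\le Q_2$ and $\varepsilon\in(0,1)$. There are $\delta,C>0$, depending only on these numbers, with the following property. Let $M$ satisfy \eqref{curv} and \eqref{cmc} for some $\mu>-1$. For every solution of \eqref{pme} there is $T$ such that, for all $t>T$:

{\rm(i)} every point of $\Gamma(t)$ is regular;

{\rm(ii)} on $\Gamma(t)$ we have $C^{-1}\le t\,r^\mu|\nabla p|\le C$, the outer normal makes an angle less than $\varepsilon$ with $\nabla r$, and the principal curvatures lie between $(1-\varepsilon)\sqrt{Q_1}\,r^\mu$ and $(1+\varepsilon)\sqrt{Q_2}\,r^\mu$;

{\rm(iii)} $\Gamma(t)$ is a smooth radial graph over $\mathbb S^{n-1}$, and $\Omega(t)$ is strictly convex.
\end{thm}

\begin{thm}[Permanent loss of regularity]\label{counter}
For every $n\ge3$ and $m>1$ there is an $n$-dimensional Cartan--Hadamard manifold, with $-C\le\mathrm{Sect}\le-c<0$, on which every solution of \eqref{pme} satisfies
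\[
H_{n-2}(\Omega(t);\mathbb Z)\ne0\quad\text{for all large }t .
\]
Every solution has singular free boundary points at arbitrarily large times.
\end{thm}

The proof of Theorem \ref{main} uses the following local result.

\begin{thm}[Flatness implies smoothness on manifolds]\label{local}
There are $\epsilon_0,\rho_0,\beta,C>0$, depending only on $n$ and $m$, with the following property. Let $g$ be a smooth metric on $B_1\subset\R^n$ for which the coordinates are harmonic and $\|g-I\|_{C^{1,1/2}}\le\epsilon_0$. Let a solution $p$ of \eqref{press} be $\epsilon_0$-close to $x_n+t$ in $B_1\times(-1,1)$. Then, in $B_{\rho_0}\times(-\rho_0,\rho_0)$, all free boundary points are regular, and $\{p>0\}=\{x_n>\gamma(x',t)\}$ with $\|\gamma(\cdot,t)\|_{C^{2,\beta}}\le C$. On this set, $|\D(p-x_n-t)|\le1/2$ and $\|\D p\|_{C^\beta}\le C$.
\end{thm}

\begin{rem}\rm
i) Condition \eqref{cmc} holds with $\delta=0$ on the noncompact symmetric spaces of rank one and on all model manifolds. On a model, two-sided bounds on the radial curvature imply \eqref{curv}. So Theorem \ref{main} covers all quasi-hyperbolic and superquadratic models of \cite{GMV,GMV2} with curvature comparable to a power, however large $Q_2/Q_1$ is.

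ii) Without symmetry, \eqref{cmc} follows from \eqref{curv} if the radial Ricci curvature is at least $-(n-1)Q'r^{2\mu}$ at infinity, with $Q'$ close enough to $Q_1$. In particular, Theorem \ref{main} applies whenever $-1-\delta'\le\mathrm{Sect}\le-1$ outside a compact set, with $\delta'=\delta'(n,m)>0$.

iii) On $\HH^n$, $\varepsilon$ is arbitrary. So the principal curvatures of $\Gamma(t)$ tend uniformly to $1$.
\end{rem}

\section{Flat free boundaries: proof of Theorem \ref{local}}\label{flat}

Constants in this section depend only on $n$ and $m$. A \emph{plane wave} is a function $\ell=\nu\cdot x+|\nu|^2t+\mathrm{const}$ with $|\nu-e_n|\le1/4$. For $v,\rho>0$, the scaling
\begin{equation}\label{scale}
p\mapsto(v\rho)^{-1}p(\rho x,\rho t/v),\qquad g_{ik}\mapsto g_{ik}(\rho x)
\end{equation}
preserves \eqref{press}. All metrics are $C^1$-close to the Euclidean one.

\begin{lem}\label{up}
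Let $\ell$ be a plane wave and $\iota\le c\rho$. Suppose that $|p-\ell_+|\le\iota$ in $\cQ_\rho$ and $p(\cdot,-\rho)=0$ in $B_{\rho/2}$. Then $p$ is $C\iota$-close to $\ell$ in $\cQ_{\rho/8}$.
\end{lem}
\begin{proof}
Scale to $\rho=1$. It suffices to show that $p(y,t_1)=0$ if $(y,t_1)\in\cQ_{1/8}$ and $\ell(y,t_1)\le-C_0\iota$, with $C_0$ large. Put $S(t)=t_1-t+C_0\iota$. For $t\le t_1$ we have $\ell(\cdot,t)\le0$ on $B_{S(t)/2}(y)$, so $p\le\iota$ there.

At $t=-1$, $p$ vanishes on $B_{S(t)/4}(y)$. Suppose that this holds at some time $t$, and let $S=S(t)$. Up to time $\min\{t+S/2,t_1\}$ we have $p\le\iota\le S/C_0$ on $B_{S/4}(y)$. By Lemma \ref{wait}, $p$ vanishes on $B_{S/8}(y)$ up to that time. After finitely many repetitions we reach $t_1$.
\end{proof}

\begin{lem}\label{imp}
There are $\vartheta,\epsilon_1>0$ and $N_0\ge1$ with the following property. Let $\epsilon\le\epsilon_1$, $g(0)=I$ and $\operatorname{Lip}(g)\le\epsilon^{N_0}$. Let $p$ be $\epsilon$-close to $x_n+t$ in $\cQ_1$, with $0\in\Gamma(0)$. Then $p$ is $\vartheta\epsilon/4$-close in $\cQ_{2\vartheta}$ to a plane wave $\ell$ with $\ell(0,0)=0$ and $|\nu-e_n|\le C\epsilon$.
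\end{lem}
\begin{proof}
\step{Step 1: a Euclidean approximation} Let $\tilde u$ solve the Euclidean PME in $\cQ_{3/4}$, with the values of $u$ on the parabolic boundary. Put $\eta=\epsilon^{N_0}$, $\varrho=\sqrt{\det g}$, $A=\varrho g^{-1}$ and $t_0=-3/4$. For the next computation we may assume, by approximation, that $u$ is positive and smooth. Set
\[
V=\int_{t_0}^t(u^m-\tilde u^m),\qquad F=\int_{t_0}^t(A-I)\nabla u^m .
\]
Caccioppoli's inequality bounds $\nabla u^m$ in $L^2(\cQ_{3/4})$, so $\|F_t\|_{L^2}\le C\eta$. Integrating both equations in time gives
\[
u-\tilde u=\Delta V+\operatorname{div}F+(1-\varrho)(u-u(t_0)),
\]
with Euclidean operators. Multiply by $V_t$, which vanishes on the lateral boundary, and integrate. In the term containing $F$, integrate by parts also in time. We get
\[
\int_{t_0}^t\!\!\int|u-\tilde u|^{m+1}+\tfrac12\|\nabla V(t)\|_2^2\le C\eta\Big(1+\sup_{t'}\|\nabla V(t')\|_2\Big).
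\]
Hence $\iint|u-\tilde u|^{m+1}\le C\eta$.

We have $\tilde p\le2$, and $\tilde p(\cdot,t_0)=0$ on $B_{2/3}$. By Lemma \ref{wait} there is a fixed $\rho\in(1/2,3/4)$ with $\tilde p(\cdot,-\rho)=0$ on $B_{1/2}$. Interpolation with the interior H\"older estimates gives $|p-\tilde p|\le C\eta^{\gamma}$ in $\cQ_\rho$, for some $\gamma\in(0,1)$. Take $N_0=2/\gamma$, so that
\[
|p-\tilde p|\le C\epsilon^2\quad\text{in }\cQ_\rho .
\]
By Lemma \ref{up}, $\tilde p$ is $C\epsilon$-close to $x_n+t$ in $\cQ_{1/16}$. So Theorem A applies to $\tilde p$.

\step{Step 2: the new plane wave} Let $\epsilon\le\vartheta$, with $\vartheta$ small. There is a free boundary point $(\tilde x,0)$ of $\tilde p$ with $|\tilde x|\le C\epsilon$. Let $\ell$ be the first order Taylor polynomial of $\tilde p$ at this point. By \eqref{press} it is a plane wave, and $|\nu-e_n|\le C\epsilon$.

The positivity set of $\tilde p$ is a Lipschitz epigraph in the direction $e_n$. Taylor's formula gives $|\tilde p-\ell|\le C\epsilon\vartheta^2$ on its closure, at distance $O(\vartheta)$ from the origin. Below the graph, $\ell\le C\epsilon\vartheta^2$, because $\ell$ increases with $x_n$. Thus
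\[
|p-\ell_+|\le C\epsilon(\vartheta^2+\epsilon)\quad\text{in }\cQ_{16\vartheta}.
\]
Also $p(\cdot,-16\vartheta)=0$ on $B_{8\vartheta}$. By Lemma \ref{up}, $p$ is $\iota$-close to $\ell$ in $\cQ_{2\vartheta}$, with $\iota=C\epsilon(\vartheta^2+\epsilon)$. Since $0\in\Gamma(0)$, we have $|\ell(0,0)|\le\iota$. Subtract this constant from $\ell$. Finally choose $\vartheta$, and then $\epsilon_1$, so that $2\iota\le\vartheta\epsilon/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
\step{Step 1: expansion at free boundary points} After Lemma \ref{imp}, rotate $\nu$ to the direction $e_n$ and apply \eqref{scale} with $\rho=\vartheta$ and $v=|\nu|$. The new pressure is $\epsilon/2$-close to $x_n+t$ in $\cQ_1$, and $\operatorname{Lip}(g)$ has been multiplied by $\vartheta$. Choose $\beta\le1/4$ with $\vartheta^\beta\ge1/2$ and $N_0\beta\le1$. Then the lemma can be iterated with $\epsilon\vartheta^{i\beta}$, $i\ge0$, and the changes of slope form a geometric series.

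Apply this at each free boundary point $X=(\bar x,\bar t)$ with $|\bar x|,|\bar t|\le1/2$, after a linear change of coordinates that makes $g(\bar x)=I$. We obtain an affine function $\ell_X$, vanishing at $X$, such that
\begin{equation}\label{exp}
\begin{gathered}
\partial_t\ell_X=g^{ik}(\bar x)\partial_i\ell_X\partial_k\ell_X,\qquad|\D\ell_X-(e_n,1)|\le\omega,\\
p\text{ is }\omega\rho^{1+\beta}\text{-close to }\ell_X\text{ in }\cQ_\rho(X)\text{ for all }\rho\le1/8 .
\end{gathered}
\end{equation}
Here $\omega\ge\epsilon_0$, and $\omega\to0$ as $\epsilon_0\to0$.

\step{Step 2: H\"older estimates} Let $p(x,t)>0$, with $|x|,|t|\le1/100$. Let $\bar x$ be a nearest point of $\Gamma(t)$, and put $d=|x-\bar x|$ and $X=(\bar x,t)$. Since $p(\cdot,t)>0$ on $B_d(x)$, \eqref{exp} gives $|\ell_X(x,t)-d|\le C\omega d$. Hence $d/3\le p\le2d$ in $\cQ_{d/4}(x,t)$.

Rescale this cylinder by \eqref{scale}, with $\rho=d$ and $v=1$. The equation for the rescaled pressure $\hat p$ is uniformly parabolic, so $\hat p$ satisfies interior Schauder bounds. In harmonic coordinates $\Delta=g^{ik}\partial_i\partial_k$. So $e=\hat p-\hat\ell_X$ solves
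\[
e_t=(m-1)\hat p\,g^{ik}e_{ik}+g^{ik}(\hat p+\hat\ell_X)_ie_k+\big(g^{ik}-g^{ik}(\bar x)\big)(\hat\ell_X)_i(\hat\ell_X)_k .
\]
We have $|e|\le C\omega d^\beta$, and the last term is $O(\epsilon_0d)$ in $C^1$. Schauder's estimate gives
\[
|\D(p-\ell_X)|+|p\nabla^2p|\le C\omega d^\beta,\qquad[\D p]_{C^\beta}+[p\nabla^2p]_{C^\beta}\le C\qquad\text{in }\cQ_{d/8}(x,t).
\]
In particular $|\D(p-x_n-t)|\le C\omega$, so $\{p>0\}$ is a Lipschitz epigraph near the origin. Any two of its points can be joined by chains of such cylinders, with sizes in geometric progression. Therefore $\D p$ and $p\nabla^2p$ are bounded in $C^\beta$ up to the free boundary, where $p\nabla^2p=0$.

\step{Step 3: tangential derivatives} Define $H$ by $p(x',H(x',z,t),t)=z$, for $z\ge0$. Then $\D H$ and $z\nabla^2H$ are bounded in $C^\beta$. Equation \eqref{press} becomes
\begin{equation}\label{hod}
H_t=z\,A^{ik}H_{ik}+B,\qquad A=(m-1)Jg^{-1}J^T,\qquad B=-|(-\nabla'H,1)|_g^2/H_z .
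\end{equation}
Here $J=\partial(x',z)/\partial x$ is a smooth function of $\nabla H$, and $g$ is evaluated at $(x',H)$. Note that $\partial B/\partial H_z\ge1/2$.

A difference quotient of $H$ in $x'$ or $t$ belongs to $C_s^{2+\beta}$ and solves a linear equation as in Theorem B. The coefficients and right-hand side of this equation are bounded in $C_s^\beta$, and the bound involves only the $C^{1,1/2}$ norm of $g$. Also $b^n\ge1/2$ at $z=0$, because $z\nabla^2H=0$ there. Hence $\nabla'H$ and $H_t$ are bounded in $C_s^{2+\beta}$. This bounds $\gamma(\cdot,t)=H(\cdot,0,t)$ in $C^{2,\beta/2}$.

Let $\partial$ denote a derivative of any order in $(x',t)$. Differentiating \eqref{hod} and repeating the argument shows that every $\partial H$ is locally in $C_s^{2+\beta}$. These bounds depend on higher derivatives of $g$.

\step{Step 4: normal derivatives} Put $q=H_z$. Solving \eqref{hod} for $zH_{zz}$ gives $zq_z=\Psi$, where $\Psi$ is a smooth function of
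\[
x',\ H,\ \nabla'H,\ H_t,\ z\nabla'^2H,\ z\nabla'q,\ q .
\]
At $z=0$ we have $\Psi_q=-B_q/A^{nn}=-\alpha$. We show by induction on $i$ that all the functions $\partial\partial_z^iq$ and $z\,\partial\partial_z^{i+1}q$ are locally bounded. For $i=0$ this is Step 3.

For $i\ge1$, the function $f=\partial\partial_z^iq$ satisfies
\[
zf_z+(i-\Psi_q)f=R\qquad\text{for }z>0 .
\]
The remainder $R$ is bounded, by the induction hypothesis and a second induction on the order of $\partial$. Moreover $zf$ is bounded, and $i-\Psi_q\ge1+\alpha/2$ for small $z$. Integration from $z=0$ therefore leaves no boundary term, and gives
\[
|f(z)|\le\int_0^z(z'/z)^{1+\alpha/2}\,|R|\,\frac{dz'}{z'}\le C .
\]
The equation then bounds $zf_z$. So $H$ is smooth up to $z=0$, and $p$ is smooth up to the free boundary. Renaming $\beta/2$ as $\beta$ completes the proof.
\end{proof}

\section{Distant free boundary points: proof of Theorem \ref{main}}\label{far}

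Constants now depend on $n,m,Q_1,Q_2$, unless stated otherwise.

\subsection{Limits of the Green potential}

\begin{prop}\label{martin}
Along a convergent diverging sequence, $\Phi_j/\Phi_j(x_j)\to k(b)/k(0)$ in $C^1_{\rm loc}$.
\end{prop}
\begin{proof}
We treat two settings together. The first is the exterior of a large ball in $M$, with the metric $\kappa^2g$, the operator $L=\kappa^{-2}\Delta$ and the function $s$ of \eqref{slow}. The second is $N$, with $L=\Delta$ and $s=b$. In both settings $|\nabla s|=1$ and $Ls\ge c$. The flow $x\mapsto x^\tau$ of $\nabla s$ expands lengths in level sets by a factor between $e^{c\tau}$ and $e^{C\tau}$, for $\tau>0$. Positive harmonic functions satisfy the Harnack inequality $|\nabla\log\psi|\le C$.

Fix $x$, and put $\tau(y)=s(y)-s(x)$. Let $\theta(y)$ be the distance from $x$ to $y^{-\tau(y)}$, measured inside the level set of $x$. Define
\[
\cC_\rho(x)=\{\tau\ge0,\ \theta\le\rho\}.
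\]
Let $\mathcal H$ be the class of positive harmonic functions that tend to zero at infinity in each $\cC_\rho(x)$. It contains $\Phi$ in the first setting and $k(b)$ in the second.

\step{Step 1: decay} On $\{\tau\ge-1\}$, the local Lipschitz constant of $\theta$ is at most $Ce^{-c\tau}$. Take a partition of unity $\{\chi_i\}$ subordinate to harmonic charts with centres $y_i$, and put $\bar\theta=\sum_i\theta(y_i)\chi_i$. Then $|\bar\theta-\theta|+|L\bar\theta|\le Ce^{-c\tau}$. For $c'$ small and $C'$ large, $\bar\theta+C'e^{-c'\tau}$ is positive and superharmonic in $\cC_1(x)$, and at least $1$ on its boundary. Thus every continuous subharmonic $\psi\ge0$ that tends to zero at infinity in $\cC_1(x)$ satisfies
\begin{equation}\label{dec}
\psi(x^\tau)\le Ce^{-c'\tau}\max_{\cC_1(x)}\psi .
\end{equation}
Fix $T$ with $Ce^{-c'T}\le1/2$ and $e^{cT}\ge4$, and apply \eqref{dec} at $y^{-T}$. For every $y$ with $\tau(y)\ge T$ we find $y'$ such that
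\begin{equation}\label{chain}
\psi(y')\ge2\psi(y),\qquad\tau(y')\ge0,\qquad\theta(y')\le\theta(y)+e^{-c(\tau(y)-T)} .
\end{equation}

\step{Step 2: a Carleson estimate} We claim that $\psi\le C\psi(x)$ on $\cC_2(x)$, for all $\psi\in\mathcal H$. Normalize $\psi(x)=1$, and let $\psi(y_0)=A$ with $y_0\in\cC_2(x)$. Iterating \eqref{chain} gives points $y_i$ with $\psi(y_i)\ge2^iA$. As long as $y_i\in\cC_3(x)$, Harnack's inequality gives $\tau(y_i)\ge C^{-1}\log(2^iA)-3$. If $A$ is large, this exceeds $T$, and the increments of $\theta$ add up to less than $1$. The whole sequence then stays in $\cC_3(x)$, where $\psi$ is bounded. This contradiction proves the claim.

\step{Step 3: a boundary Harnack inequality} Let $\psi_1,\psi_2\in\mathcal H$ equal $1$ at $x$. Put
\[
E_i=\{0\le\tau\le(i+1)T,\ \theta\le1+2^{-i}\},\qquad A_i=\max_{E_i}\psi_1/\psi_2 .
\]
Then $A_0\le C$. The subharmonic function $\psi=(\psi_1-A_i\psi_2)_+$ vanishes on $E_i$, and is at most $C$ on $\cC_2(x)$.

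Start the chain \eqref{chain} at a point $y\in E_{i+1}$ with $\psi(y)>0$. While $\theta\le1+2^{-i}$, its points have $\tau>(i+1)T$, so each step increases $\theta$ by at most $4^{-i}$. The chain therefore remains in $\cC_2(x)$ for $\lfloor2^{i-1}\rfloor$ steps, and $\psi(y)\le C2^{-2^{i-1}}$. Since $\psi_2\ge e^{-C(i+1)}$ on $E_{i+1}$, we get
\[
A_{i+1}\le A_i+Ce^{Ci}\,2^{-2^{i-1}} .
\]
The increments are summable. Hence $\psi_1\le C\psi_2$ on $\cC_1(x)$.

\step{Step 4: conclusion} On $N$, the sets $\cC_1(x^{-\tau})$ exhaust the space as $\tau\to\infty$. So $\sup_N\psi/k\le C\inf_N\psi/k$ for every $\psi\in\mathcal H$. Let $\lambda$ be this infimum. If $\psi-\lambda k$ were not zero, it would belong to $\mathcal H$, and its ratio to $k$ would have infimum $0$. This is impossible. So $\mathcal H$ consists of the multiples of $k$.

On $M_j$, Steps 1 and 2 give $\Phi_j(x^\tau)\le Ce^{-c'\tau}\Phi_j(x)$ for all distant $x$. By Harnack's inequality and elliptic estimates, $\Phi_j/\Phi_j(x_j)$ has subsequential limits in $C^1_{\rm loc}$. Each limit is positive and harmonic and inherits this decay, so it belongs to $\mathcal H$.
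\end{proof}

\begin{lem}\label{gap}
There is $\delta_1>0$ with the following property. If \eqref{cmc} holds with $\delta\le\delta_1$, there are $R_1$ and a function $\eta(t)\downarrow0$, both depending on $M$ and $u_0$, such that
\begin{equation}\label{gap1}
0\le\Phi-w\le C\kappa^{-2}(\Phi/t)^{1/m}+\eta(t)\Phi\qquad\text{for }r\ge R_1,\ t>0 .
\end{equation}
For all large $t$,
\begin{equation}\label{gap2}
c\le t^\alpha\kappa^{2m\alpha}\Phi\le C\qquad\text{on }\Gamma(t).
\end{equation}
\end{lem}
\begin{proof}
Proposition \ref{martin} and an argument by contradiction give $\delta_1$ such that $|\nabla\log\Phi|\ge\kappa/(2\Lambda)$ for large $r$. Let $F=\kappa^{-2}\Phi^{1/m}$. By \eqref{slow} and $|\nabla\log\Phi|\le C\kappa$,
\[
\frac{\Delta F}F=-\frac{m-1}{m^2}|\nabla\log\Phi|^2+o(\kappa^2)\le-c\kappa^2\qquad\text{for }r\ge R_1 .
\]
Thus $-\Delta F\ge c\Phi^{1/m}$. On the other hand, $\Phi-w=\cG u(t)$ vanishes at infinity, and $-\Delta\cG u(t)=u\le(\alpha\Phi/t)^{1/m}$. The maximum principle gives \eqref{gap1}, with $\eta(t)=\max_{r=R_1}\cG u(t)/\Phi$.

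Since $w=0$ on $\Gamma(t)$, \eqref{gap1} gives the upper bound in \eqref{gap2}. The lower bound follows from Lemma \ref{pot}(iii), with $\rho=1/\kappa(x)$, and Harnack's inequality.
\end{proof}

\subsection{The limit problem}

Fix a positive multiple $h$ of $k(b)$ on $N$. Consider continuous functions $W\ge0$ on $N\times\R^+$ that are $C^1$ in time and $C^2$ in space. We call $W$ \emph{admissible} if, for some constants $c,C>0$,
\begin{equation}\label{adm}
\begin{gathered}
0\le\Delta W\le C(h/t)^{1/m},\qquad0\le h-W\le C(h/t)^{1/m},\\
W=0\quad\text{where }t^\alpha h\le c .
\end{gathered}
\end{equation}

\begin{lem}\label{uniq}
If $W_1,W_2$ are admissible, $\partial_tW_1\le(\Delta W_1)^m$ and $\partial_tW_2\ge(\Delta W_2)^m$, then $W_1\le W_2$.
\end{lem}
\begin{proof}
Let $\epsilon>0$ and $Z=W_1-W_2-\epsilon h$. By \eqref{adm}, $Z\le0$ outside a slab $S=\{c<t^\alpha h<C_\epsilon\}$. In $S$ we have $Z_t\le A\Delta Z$, with a coefficient $0\le A\le C/t$. Put
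\[
\Theta=t^{-\gamma}\big(2h/c-t^{-\alpha}\big),\qquad\gamma=\alpha c/(2C_\epsilon).
\]
In $\overline S$ we have $\Delta\Theta=0$, $\Theta_t\ge0$ and $\Theta\ge t^{-\gamma}h/c$. Hence, for any $t_0>0$, $Z\le h\le ct_0^\gamma\Theta$ in $S$ at time $t_0$.

Let $E\ge0$ be a smoothed distance function on $N$, with $|\Delta E|\le C$. For $t\ge t_0$, the function $E+C't$ is a strict supersolution in $S$ if $C'$ is large, and $Z$ is bounded in $S$. The maximum principle gives $Z\le ct_0^\gamma\Theta+\iota(E+C't)$ in $S\cap\{t\ge t_0\}$, for every $\iota>0$. Let $\iota\to0$, then $t_0\to0$, then $\epsilon\to0$.
\end{proof}

\begin{prop}\label{wave}
The equation $W_t=(\Delta W)^m$ has exactly one admissible solution, and it depends only on $(b,t)$. The pressure $P$ of $U=\Delta W$ is positive exactly where $b<\zeta(t)$, for a nondecreasing function $\zeta$. There is $v>0$ with the following property. For every $\iota>0$, every compact subset of $\R^2$ and all small $\rho$, the function
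\[
P^\rho(x,\tau)=\rho^{-1}P(\zeta(1)+\rho x,1+\rho\tau)
\]
is $\iota$-close to $v(v\tau-x)$ on that set.
\end{prop}
\begin{proof}
\step{Step 1: existence} Uniqueness follows from Lemma \ref{uniq}. On functions of $b$, the Laplacian is $\Delta_a=\partial_b^2+a\partial_b$. In the variable $\xi=h(b)\in(0,\infty)$ it becomes $\sigma(\xi)\partial_\xi^2$, where $\sigma=h'(b)^2$ satisfies
\[
\Lambda^{-2}\xi^2\le\sigma\le\Lambda^2\xi^2,\qquad0\le\xi\sigma'/\sigma\le2\Lambda^2 .
\]
Its Green function with respect to the measure $d\xi/\sigma$ is $\min\{\xi,\xi'\}$.

Solve $u_t=\Delta_au^m$ with a bounded continuous datum of unit mass that is nondecreasing in $\xi$ and supported in $\{\xi\ge j\}$. The potential of this datum is at most $\xi$, and equals $\xi$ for $\xi\le j$. Parts (i) and (iii) of Lemma \ref{pot} hold with the same proofs, and
\[
\cG u(t)\le Ct^{-1/m}\int_0^\infty\min\{\xi,\xi'\}\,\xi'^{\,1/m-2}\,d\xi'\le C(\xi/t)^{1/m}.
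\]
As $j\to\infty$, a subsequence converges to a solution $U$ that satisfies \eqref{BC} and is nonincreasing in $b$. The function $W=\int_0^tU^m$ is admissible, and $\Delta W=U$. This also gives $\zeta$.

Fix $b_1$ with $U(b_1,1/4)>0$. In the rest of the proof, constants may depend on $U$.

\step{Step 2: nondegeneracy} Let $\nu=2m\Lambda^2$ and $\lambda>1$. The function $\lambda^{-1}W(\lambda\xi,\lambda^{-\nu}t)$ is admissible. It is a subsolution, because $\sigma(\lambda\xi)\le\lambda^{2\Lambda^2}\sigma(\xi)$. By Lemma \ref{uniq} it is at most $W$. Differentiating at $\lambda=1$ gives $\xi W_\xi-W\le\nu tW_t$.

Let $\xi_0=h(\zeta(t))$. By convexity, $W\le(\xi-\xi_0)W_\xi$ for $\xi>\xi_0$. Hence
\[
\xi_0W_\xi\le\nu tU^m=\nu t(\sigma W_{\xi\xi})^m .
\]
Integration gives $W_\xi\ge c(\xi-\xi_0)^{m\alpha}$ locally. Therefore
\begin{equation}\label{nondeg}
P\ge c(\zeta(t)-b)\qquad\text{for }b_1\le b\le\zeta(t),\ 1/2\le t\le2 .
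\end{equation}

\step{Step 3: semiconvexity} Mollify $a$, and mollify and lift the data of Step 1. Then $P$ is a locally uniform limit of smooth, bounded, positive pressures that are nonincreasing in $b$. For these, $q=-P_b\ge0$ and $Z=\Delta_aP$ satisfy
\begin{align*}
q_t&=(m-1)P\Delta_aq-(m+1)qq_b+(m-1)(a'Pq-aq^2),\\
Z_t&\ge(m-1)P\Delta_aZ+2mP_bZ_b+(m-1)Z^2-2a'q^2 .
\end{align*}
On $\{b\ge b_1,\ 1/2\le t\le2\}$ the approximations are uniformly bounded. Near $b=b_1$ their equations are uniformly parabolic, so $q$ and $Z$ are uniformly bounded at $b=b_1$. Since $a\ge\Lambda^{-1}$, the maximum principle gives $q\le C/(t-1/2)$. It then gives $Z\ge-C/(t-5/8)$ for $t>5/8$. In the limit,
\[
|P_b|\le C,\qquad P_{bb}\ge-C\qquad\text{for }b\ge b_1,\ 3/4\le t\le2 .
\]
So the one-sided slope $v=-P_b(\zeta(1)^-,1)$ exists. It is positive by \eqref{nondeg}.

\step{Step 4: blow-up} The functions $P^\rho$ are locally uniformly bounded. For $\tau\le0$ this follows from \eqref{BC}. For $\tau\ge0$ it follows by comparison with $C(C(t-1)+\zeta(1)-b)_+$ on $\{b\ge b_1\}$. Any limit $\tilde P$ as $\rho\to0$ is a Euclidean pressure on $\R^2$. It is convex in $x$ and nondecreasing in $\tau$, and $\tilde P(x,0)=v(-x)_+$. For $\tau\ge0$, uniqueness for the Cauchy problem \cite[Chapters 12 and 13]{Vaz07} gives $\tilde P=v(v\tau-x)_+$.

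In the positivity set, $\tilde P_{xx}\ge0$ is a supersolution of a locally uniformly parabolic equation, and it vanishes at $\tau=0$. Every point of this set with $\tau<0$ is joined to $\{\tau=0\}$ by a vertical segment inside the set. By the strong maximum principle, $\tilde P_{xx}=0$ there. So $\tilde P_\tau=\tilde P_x^2$ and $\tilde P_{x\tau}=0$. Hence $\tilde P=v(v\tau-x)_+$ for $\tau<0$ as well.

Thus $P^\rho\to v(v\tau-x)_+$ locally uniformly. By \eqref{nondeg}, $P^\rho$ vanishes on any compact subset of $\{x>v\tau\}$ once $\rho$ is small.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that (i) or (ii) fails for each of the choices $\delta=1/j$, $C=j$. Then there are $M_j$, $u_j$ and points $x_j\in\Gamma(t_j)$ at which it fails, with $t_j$ as large as we wish. By Lemma \ref{pot}(ii), we may assume that they form a convergent diverging sequence. We may also assume that $\eta_j(t_j/j)\le1/j$ in \eqref{gap1}.

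\step{Step 1: the limit solution} Put $\kappa_j=\kappa(x_j)$ and
\[
U_j(x,t)=(\kappa_j^2t_j)^\alpha u_j(x,t_jt),\qquad W_j=\int_0^tU_j^m,\qquad h_j=t_j^\alpha\kappa_j^{2m\alpha}\Phi_j .
\]
Then $U_j$ solves the PME for the metric $g_j$, with pressure $P_j=\kappa_j^2t_jp_j(x,t_jt)$. By \eqref{gap2} and Proposition \ref{martin}, a subsequence of $h_j$ converges to a positive multiple $h$ of $k(b)$.

On any fixed ball around $x_j$, and for large $j$, Lemmas \ref{pot} and \ref{gap} give
\[
\Delta_{g_j}W_j=U_j\le(\alpha h_j/t)^{1/m},\qquad U_j=0\ \text{ where }t^\alpha h_j\le c,
\]
\[
0\le h_j-W_j\le C(h_j/t)^{1/m}+h_j/j\qquad\text{for }t\ge1/j .
\]
By the H\"older estimates, a subsequence of $U_j$ converges locally uniformly. The corresponding limit of $W_j$ is an admissible solution of $W_t=(\Delta W)^m$. So the limit of $U_j$ is the function $U$ of Proposition \ref{wave}.

We also need the following fact: for large $j$, $U_j$ vanishes on any given compact subset of the interior of $\{U=0\}$. Indeed, by \eqref{BC}, each interior point $(y,t)$ of this set has a ball $B\ni y$ and a time $t_1>t$ with $U=0$ on $\overline B\times(0,t_1]$. On $B$, the functions $U_j$ vanish up to a fixed positive time, and they tend to zero uniformly up to time $t_1$. Now apply Lemma \ref{wait}. Since $x_j\in\Gamma(t_j)$, this fact and uniform convergence imply $\zeta(1)=0$.

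\step{Step 2: flatness and regularity} Take convergent harmonic charts centred at $x_j$, with $g_j(0)=I$ and $\nabla b_j(0)=-e_n$. In the limit chart, $b=-x_n+O(|x|^2)$. By Proposition \ref{wave} we can fix $\rho$ so small that
\[
(v\rho)^{-1}P(\rho x,1+\rho t/v)
\]
is $\epsilon_0/2$-close to $x_n+t$ in $B_2\times(-2,2)$. We can also require that the metrics $g_j(\rho x)$ satisfy the hypothesis of Theorem \ref{local}. By Step 1, the same rescaling of $P_j$ is $\epsilon_0$-close to $x_n+t$ in $B_1\times(-1,1)$ for large $j$.

By Theorem \ref{local}, $(x_j,t_j)$ is regular, and $v/2\le t_j\kappa_j|\nabla p_j|\le2v$ at this point. The graphs that represent $\Gamma(t_j)$ are bounded in $C^{2,\beta}$. By Step 1 they converge uniformly to $\{b=0\}$, so they converge in $C^2$. The metrics converge in $C^1$. Hence the normals and second fundamental forms at $x_j$ converge to those of $\{b=0\}$ at $x_\infty$. By \eqref{lim}, both (i) and (ii) hold at $(x_j,t_j)$ for large $j$. This is a contradiction.

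\step{Step 3: the global shape} For large $t$, the bounded set $\Omega(t)$ contains $o$. By (ii), rays from $o$ cross $\Gamma(t)$ transversally, and only outwards. So each ray crosses exactly once, and $\Gamma(t)$ is a smooth radial graph. A geodesic in $\overline{\Omega(t)}$ cannot touch $\Gamma(t)$ at an interior point of the geodesic, because the principal curvatures are positive. So the pairs of points whose geodesic lies in $\Omega(t)$ form a nonempty, open and closed subset of the connected set $\Omega(t)\times\Omega(t)$. This proves (iii).
\end{proof}

\section{The counterexample: proof of Theorem \ref{counter}}\label{cex}

We alter $\HH^n$ inside a sequence of tubes. The Green potential will be very small on the axis of each tube, so the solution surrounds the axis before reaching it. In this section, constants depend only on $n$ and $m$. In particular, they do not depend on the small parameter $\epsilon$.

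\step{Step 1: the manifold} Choose a smooth function $f_0$ that vanishes on $[0,1]$ and equals $\cosh\rho$ for $\rho\ge3$. We require $f_0''$ to be positive on $(1,\infty)$ and nondecreasing near $1$. Such a function exists, since the matching conditions are
\[
\int_1^3f_0''\,d\rho=\sinh3,\qquad\int_1^3(3-\rho)f_0''\,d\rho=\cosh3,
\]
and $0<\coth3<2$. It satisfies $f_0',f_0''\ge cf_0$. Put $f=\epsilon\cosh\rho+(1-\epsilon)f_0$.

In Fermi coordinates around a geodesic of $\HH^n$, consider the metric
\begin{equation}\label{tube}
d\rho^2+\sinh^2\!\rho\,d\omega^2+f(\rho)^2dz^2,\qquad\omega\in\mathbb S^{n-2},\ z\in\R .
\end{equation}
It is the original metric for $\rho\ge3$. For $\rho\le1$ it is isometric to a hyperbolic tube, through $z\mapsto\epsilon z$. Its curvature operator is diagonal, with entries $-1$, $-f''/f$ and $-f'\coth\rho/f$. So $-C(\epsilon)\le\mathrm{Sect}\le-c$.

Use the half-space model with points $x=(x',y)$, $y>0$, and put $s=-\log|x|$. Choose a geodesic $A_0$ whose $5$-neighbourhood lies in $\{2<s<3\}$ and stays at distance more than $1$ from the vertical axis. A small semicircle will do. Let $A_j=e^{-5j}A_0$ for $j\ge0$, and use the metric \eqref{tube} around every $A_j$. The result is a Cartan--Hadamard manifold $M$ with pinched negative curvature. By McKean's inequality \cite{McK},
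\begin{equation}\label{mck}
\int_M\varphi^2\le C\int_M|\nabla\varphi|^2\qquad\text{for compactly supported }\varphi .
\end{equation}

Let $a_j=(0,e^{-5j})$ and $\Phi_j=\Phi(a_j)$. Let $\Sigma_j$ be the image under $x\mapsto e^{-5j}x$ of the sphere $\{\rho=4,\ z=0\}$ around $A_0$. Fix $j_0\ge0$ with $\operatorname{supp}u_0\subset\{s<5j_0-2\}$. Since $n\ge3$, the unmodified region is connected. Harnack chains inside it give, for $j\ge j_0$,
\begin{equation}\label{har}
c\Phi_j\le\Phi_{j+1}\le C\Phi_j,\qquad c\Phi_j\le\Phi\le C\Phi_j\ \text{ within distance $1$ of }\Sigma_j .
\end{equation}

\step{Step 2: integral bounds} Put $q=1+1/m$. Let $\psi>0$ be harmonic in $\{s>5j-2\}$ and tend to zero at infinity. The slab $\{|s-5j|<2\}$ is unmodified. The boundary Harnack inequality at infinity \cite{AS}, applied to $\psi$ and $y^{n-1}$, gives
\[
\psi\le C\psi(a_j)\,(y/|x|)^{n-1}\qquad\text{on }S_j=\{|s-5j|\le1\}.
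\]
Since $q>1$, the integral $\int_{S_j}\psi^q$ is therefore comparable to $\psi(a_j)^q$.

Apply Caccioppoli's inequality to $(\psi-\iota)_+^{q/2}$, with a cutoff $\chi(s)$ whose gradient is supported in $S_j$. Use \eqref{mck} and let $\iota\to0$. This gives
\begin{equation}\label{cac}
\int_{\{s>5j-1\}}\psi^q\le C\int_{S_j}\psi^q\le C\psi(a_j)^q .
\end{equation}
In the same way, $\int_{\{s<5j+1\}}\psi^q\le C\psi(a_j)^q$ if $\psi$ is instead harmonic in $\{s<5j+2\}$. With a cutoff around $\operatorname{supp}u_0$, the same argument gives $\Phi\in L^q(M)$.

Let $E_j=\int_{\{s>5j-1\}}\Phi^q$. By \eqref{cac}, $E_j\le C(E_j-E_{j+1})$, and $E_j$ is comparable to $\Phi_j^q$. So there is $\lambda\in(0,1)$ with
\begin{equation}\label{geom}
\Phi_i\le C\lambda^{i-j}\Phi_j\qquad\text{for }i\ge j\ge j_0 .
\end{equation}

\step{Step 3: the sphere $\Sigma_i$ is reached} Let $x\in\Sigma_i$ and $G_x=G(x,\cdot)$. We claim that, for all $i$ large in terms of $u_0$ and $\epsilon$,
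\begin{equation}\label{wet}
\int_MG_x\,\Phi^{1/m}\le C\Phi_i^{1/m}.
\end{equation}
The Green function of $M$ is at most the Euclidean one at the same distance. The maximum principle outside $B_{1/2}(a_j)$ therefore gives $G(a_j,\cdot)\le C\Phi/\Phi_j$ there. Hence $G_x(a_j)\le C\Phi_i/\Phi_j$ for $j_0\le j\le i$.

For $j_0<j\le i$, H\"older's inequality, Step 2 and \eqref{har} give
\[
\int_{\{5j-4<s<5j+1\}}G_x\Phi^{1/m}\le CG_x(a_j)\Phi_j^{1/m}\le C\Phi_i^{1/m}(\Phi_i/\Phi_j)^{1-1/m}.
\]
By \eqref{geom}, the sum of these terms is at most $C\Phi_i^{1/m}$. The region $\{s<5j_0+1\}$ contributes at most
\[
CG_x(a_{j_0})\|\Phi\|_q^{1/m}=O(\Phi_i)=o(\Phi_i^{1/m}).
\]
Finally, $\int_{B_1(x)}G_x\le C$. Also $\|G_x\|_{L^q(M\setminus B_1(x))}\le C$, by Caccioppoli's inequality and \eqref{mck}. So \eqref{har} and \eqref{cac} bound the contribution of $\{s>5i+1\}$ by $C\Phi_i^{1/m}$. This proves \eqref{wet}.

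By Lemma \ref{pot}(i), $w(x,t)\ge c\Phi_i-C(\Phi_i/t)^{1/m}$. Thus there is $C_1=C_1(n,m)$ such that, for large $i$,
\begin{equation}\label{wet2}
\Sigma_i\subset\Omega(t)\qquad\text{if }t\,\Phi_i^{m-1}\ge C_1 .
\end{equation}

\step{Step 4: the axis $A_i$ is not reached} In the tube around $A_i$, the function $(\Phi-\iota)_+^q$ is $C^1$, subharmonic and compactly supported. By the divergence theorem, its integral with respect to $d\omega\,dz$ is a nondecreasing function of $\rho$. For $\rho\le1$, the volume element of \eqref{tube} carries the factor $\epsilon$. Letting $\iota\to0$, we get
\[
\int_{\{\rho<1\}}\Phi^q\le C\epsilon\int_{\{3<\rho<4\}}\Phi^q\le C\epsilon\,\Phi_i^q .
\]
The region $\{\rho<1\}$ is hyperbolic, so the mean value inequality gives $\Phi\le C\epsilon^{1/q}\Phi_i$ on $\{\rho\le1/2\}$. By Lemma \ref{pot}(iii),
\begin{equation}\label{dry}
A_i\cap\Omega(t)=\emptyset\qquad\text{if }t\,\Phi_i^{m-1}\le c\,\epsilon^{-(m-1)/q}.
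\end{equation}

\step{Step 5: topology} By \eqref{har} and \eqref{geom}, there is $C_2=C_2(n,m)$ such that every large $t$ has a large index $i$ with $C_1\le t\Phi_i^{m-1}\le C_2$. Fix $\epsilon=\epsilon(n,m)$ so small that $c\,\epsilon^{-(m-1)/q}\ge C_2$. By \eqref{wet2} and \eqref{dry},
\[
\Sigma_i\subset\Omega(t)\subset M\setminus A_i .
\]
The sphere $\Sigma_i$ bounds a disc that meets the properly embedded line $A_i$ once, transversally. So its class in $H_{n-2}(M\setminus A_i)$ is nonzero, and hence so is its class in $H_{n-2}(\Omega(t))$.

Suppose that all free boundary points with $t>T$ were regular. Then the compact hypersurfaces $\Gamma(t)$ would move by a smooth isotopy, and the inclusions $\Omega(t_1)\subset\Omega(t_2)$ would be homotopy equivalences for $T<t_1<t_2$. But these sets exhaust the contractible space $M$. So every cycle of positive dimension in $\Omega(t_1)$ bounds in some $\Omega(t_2)$. This contradicts $H_{n-2}(\Omega(t_1))\ne0$, and Theorem \ref{counter} is proved. \qed

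\section{Comments and open problems}\label{comm}

\noindent$\bullet$ {\bf The exact speed.} Suppose in Theorem \ref{main} that $r^{-\mu}\Delta r$ tends to a constant $a_0$. Then $a\equiv a_0$. By Lemma \ref{uniq}, the limit is the travelling wave found on $\HH^n$ in \cite{V},
\[
P=\frac\alpha{a_0t}\Big(\frac\alpha{a_0}\log t-b\Big)_+ .
\]
The $C^\beta$ bound for $\D p$ in Theorem \ref{local} then shows that the normal velocity $|\nabla p|$ satisfies $t\,r^\mu|\nabla p|\to\alpha/a_0$, uniformly on $\Gamma(t)$.

\medskip\noindent$\bullet$ {\bf Surfaces.} For $n=2$ we do not know whether eventual smoothness holds without \eqref{cmc}. Our example needs the complement of the tubes to be connected. Hedenmalm and Shimorin \cite{HS} proved that Hele-Shaw flow from a point creates no holes on real-analytic Cartan--Hadamard surfaces. This suggests that the answer may be positive.

\medskip\noindent$\bullet$ {\bf Dependence on $m$.} Our constant $\delta$ comes from compactness and is not explicit. The manifold of Theorem \ref{counter} depends on $m$. It is open whether, on a given pinched manifold, eventual smoothness holds for all $m$ close to $1$.

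\medskip\noindent$\bullet$ {\bf The quasi-Euclidean range.} We have not treated $\mu\le-1$. There the curvature scale is no longer small compared with $r$, and the limit spaces are incomplete. Theorem \ref{local} reduces eventual smoothness in that range to flatness.

\noindent\emph{Mathematics Subject Classification}: 35R35, 35K65, 35B65, 35B40, 58J35.

\noindent\emph{Keywords and phrases}: porous medium equation, Cartan--Hadamard manifolds, free boundary regularity, eventual convexity, Green function.

\end{document}
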